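\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{rema}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbK}{\mathbb{K}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\msL}{\mathscr{L}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Successive minima and Mahler exponents]{Successive minima and Mahler exponents \\ of algebraic Laurent series}
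\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $n$, the set of values of Mahler's exponent $w_n$ on the algebraic Laurent series over a finite field: it consists of $0,1,\dots,n-1$ and all rational numbers $\geq n$. This solves a problem of T. Ooto for $w_n$. The main step is an asymptotic formula for all successive minima of a system of linear forms with algebraic coefficients over a global function field. In contrast to the theorem of Faltings and W\"ustholz in characteristic $0$, the main term is in general homogeneous only under powers of the characteristic. It is given by the limit Harder--Narasimhan slopes of bundles with constant filtrations, and the error term is of square-root size, which is optimal. We also deduce that the exponent of any algebraic matrix is rational or infinite, and that the same holds for the uniform exponents of an algebraic pair.
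\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{}
Let $k$ be a finite field with $q$ elements, and equip $k(\!(T^{-1})\!)$ with the absolute value $|\xi| := q^{\deg \xi}$. An element of this field is called an {\it algebraic Laurent series} if it is algebraic over $k(T)$. For an integer $n \geq 1$, {\it Mahler's exponent} $w_n(\xi)$ is the supremum of the real numbers $w$ such that
\[
0 < |P(\xi)| \leq H(P)^{-w}
\]
for infinitely many $P \in k[T][X]$ of degree $\leq n$ in $X$. Here, $H(P)$ is the largest absolute value of a coefficient of $P$. Koksma's exponent $w_n^*(\xi)$ is defined similarly, by means of the inequality $0<|\xi-\alpha| \leq H(\alpha)^{-w-1}$ in algebraic elements $\alpha$ of degree $\leq n$.

For a real algebraic number of degree $d$, Schmidt's Subspace Theorem gives $w_n = \min\{n, d-1\}$. K. Mahler observed that the analogous statement in positive characteristic fails already for $n=1$ (cf.~\cite{Mah}). Since then, exact exponents have been obtained mostly for series of {\it Class I}, i.e., those which are fractional linear transforms of one of their Frobenius powers. B. de Mathan proved that $w_1$ is rational on this class (cf.~\cite{Mat}), and W. M. Schmidt and D. Thakur showed that all rational values $\geq 1$ occur (cf.~\cite{Sch}, \cite{Tha1}). For upper bounds on $w_1$ outside Class I, we refer to \cite{Fir}, \cite{KTV}, and \cite{LaMa}. For examples concerning $n \geq 2$, we refer to \cite{AyOo} and \cite{Tha2}.

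The work closest to ours is that of T. Ooto. He proved that every rational number $>2n-1$ is the value of $w_n$ and of $w_n^*$ at some series of Class I. He then posed the problem of determining the set of values of $w_n$ (resp., $w_n^*$) on all algebraic Laurent series, and recorded that the existence of an irrational value was undecided even for $n=1$ (cf.~\cite[\S\,2]{Oot}). Our first result solves this problem for Mahler's exponent.

\begin{intthm}[cf. Theorem \ref{spectrum}] \label{TA}
For every finite field $k$ and every $n \geq 1$, the set of values of $w_n$ on the algebraic Laurent series over $k$ is
\[
\{0, 1, \dots, n-1\} \cup \{ w \in \mbQ \mid w \geq n\}.
\]
\end{intthm}

The rationality contained in this assertion is not peculiar to the powers of one series. Let $\Theta$ be an $m \times l$ matrix over $k(\!(T^{-1})\!)$. We use maximum norms, and write $\|\cdot\|$ for the distance to $k[T]^m$. The {\it exponent} $\omega(\Theta)$ (resp., the {\it uniform exponent} $\widehat{\omega}(\Theta)$) is the supremum of the real numbers $\omega$ such that the system
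\begin{equation} \label{system}
x \in k[T]^l, \qquad 0 < |x| \leq H, \qquad \|\Theta x\| \leq H^{-\omega}
\end{equation}
is solvable for arbitrarily large $H$ (resp., for all large $H$).

\begin{intthm}[cf. Theorem \ref{matrix}] \label{TB}
Suppose that the entries of $\Theta$ are algebraic. Then $\omega(\Theta)$ is rational or infinite, and so is $\widehat{\omega}(\Theta)$ when $l+m=3$. If $\omega(\Theta)$ is finite, then there exists $c>0$ such that
\[
\|\Theta x\| \geq |x|^{-\omega(\Theta)} \cdot q^{-c\sqrt{1+\deg x}}
\]
for every nonzero $x \in k[T]^l$.
\end{intthm}

\subsection{}
Both theorems rest on a description of successive minima. A system of linear forms in $N$ variables over a global function field, together with a vector $a \in \mbR^I$ of logarithmic bounds for these forms, defines a vector bundle $E(a)$ on a curve (cf. \S\,\ref{SSsystems}). Its Harder--Narasimhan slopes $\mu_1 \geq \cdots \geq \mu_N$ play the role of the successive minima. On the projective line, they are exactly the negatives of the logarithms of the minima studied in the parametric geometry of numbers (cf.~\cite{RoWa}).

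For algebraic linear forms over a number field, the logarithms of the minima are asymptotically linear along each ray in the parameter space (cf.~\cite{FaWu}, \cite{BrSa}). The following is the corresponding statement in positive characteristic.

\begin{intthm}[cf. Theorems \ref{limit} and \ref{polyhedral}] \label{TC}
For each algebraic system of rank $N$, there exist a power $q_0>1$ of $q$ and Lipschitz functions $\Lambda_1 \geq \cdots \geq \Lambda_N$ on $\mbR^I$ with the following properties:
\begin{itemize}
\item[(i)] For all $i$ and $a$, we have $\Lambda_i(q_0 a) = q_0 \Lambda_i(a)$ and
\[
\mu_i(E(a)) = \Lambda_i(a) + O\bigl(1+\sqrt{|a|}\bigr).
\]
\item[(ii)] On each connected component of the open set $\{\Lambda_j > \Lambda_{j+1}\}$, the sum $\Lambda_1 + \cdots + \Lambda_j$ is the minimum of finitely many affine functions with rational coefficients.
\end{itemize}
\end{intthm}

The $\Lambda_i$ need not be linear along rays, and the error term cannot be replaced by $o(\sqrt{|a|})$ (cf. Remark \ref{optimal}).

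To prove (i), we regard the coefficients of the forms as constants. This produces a second family of bundles $\mcE(a)$, which we compare with $E(Qa)$ for powers $Q$ of $q$. The proof draws on several known ideas. Treating $b$ and $u^Q$ as functions of independent variables comes from the method of Stepanov and Bombieri (cf.~\cite{Bom}). Spaces of multipliers that are almost stable under the coefficients were used by N. Steinmetz and J. T.-Y. Wang (cf.~\cite{Ste}, \cite{Wan}). The relation between global sections and slopes of Frobenius pull-backs is familiar from Hilbert--Kunz theory (cf.~\cite{Bre}, \cite{Tri}). Finally, (ii) is deduced from a version with real weights of A. Langer's stabilization theorem for Harder--Narasimhan filtrations (cf.~\cite{Lan}), which we prove directly.

We note what is left open. Our construction shows that $w_n^*$ takes every rational value $>n$ on algebraic series (cf. Theorem \ref{realize}), but we do not determine all its values for $n \geq 2$. Nor do we decide whether $\widehat{\omega}(\Theta)$ can be irrational when $l+m \geq 4$.

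\section{Vector bundles associated to linear forms}

In this section, we introduce the two families of bundles to be compared. By a {\it curve}, we mean a smooth, projective, and geometrically connected curve over a field.

\subsection{Slopes}
Let $E$ be a vector bundle of rank $N$ on a curve of genus $g$. Denote by $\mu_1(E) \geq \cdots \geq \mu_N(E)$ the slopes of the graded pieces of its Harder--Narasimhan filtration, each repeated according to the rank. We set $\sigma_j(E) := \mu_1(E) + \cdots + \mu_j(E)$. The following facts are standard (cf.~\cite[\S\S\,1.3, 1.6, 3.2]{HuLe}):
\begin{itemize}
\item A subsheaf of $E$ of rank $j$ has degree at most $\sigma_j(E)$.
\item If $E \subseteq E'$ have the same rank, then $\mu_i(E) \leq \mu_i(E')$ for all $i$. Twisting by a divisor adds its degree to each $\mu_i$.
\item The filtration is compatible with extension of the base field and with pull-back by finite separable morphisms.
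\end{itemize}

\begin{lemma} \label{slopes}
\begin{itemize}
\item[(i)] If the curve has a rational point $o$, then
\[
\Bigl| h^0(E) - \sum_{i=1}^N \max\{\mu_i(E), 0\} \Bigr| \leq N(g+1).
\]
\item[(ii)] Suppose that $\mu_j(E) > \mu_{j+1}(E)$, and let $F$ be the step of rank $j$ in the Harder--Narasimhan filtration. Then every subbundle $F' \neq F$ of rank $j$ satisfies
\[
\deg F' \leq \sigma_j(E) - (\mu_j(E) - \mu_{j+1}(E)).
\]
\end{itemize}
\end{lemma}
\begin{proof}
A semistable bundle of negative slope has no nonzero sections. If it has rank $r$ and slope $\mu \geq 0$, then its twist by $2g \cdot o$ has vanishing $H^1$, so its $h^0$ is at most $r(\mu+g+1)$. This gives the upper bound for $h^0(E)$ in (i). The lower bound is the Riemann--Roch inequality for the largest step of the filtration whose slopes are all nonnegative.

For (ii), let $j-s$ be the rank of $F \cap F'$, so that $s \geq 1$. Then
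\[
\deg F + \deg F' \leq \sigma_{j-s}(E) + \sigma_{j+s}(E) \leq 2\sigma_j(E) - s(\mu_j(E) - \mu_{j+1}(E)).
\]
Since $\deg F = \sigma_j(E)$, the assertion follows.
\end{proof}

\subsection{Algebraic systems} \label{SSsystems}
Let us fix a curve $C$ over $k$, with function field $K$. We identify a closed point $v$ with its normalized valuation, and write $K_v$ for the completion.

\begin{defi}
An {\bf algebraic system} of rank $N$ is a pair
\[
\msL := (S, \{A_v\}_{v \in S}),
\]
where $S$ is a nonempty finite set of closed points of $C$ and each $A_v \in \mathrm{GL}_N(K_v)$ has entries algebraic over $K$. The rows of $A_v$ are regarded as linear forms $L_{v,1}, \dots, L_{v,N}$. We say that $\msL$ is {\bf split} if $S \subseteq C(k)$ and $A_v \in \mathrm{GL}_N(K)$ for every $v \in S$.
\end{defi}

Let us fix such a system, and set $I := S \times \{1, \dots, N\}$ and $D := \sum_{v \in S} v$. We write $|a|$ for the maximum norm of $a \in \mbR^I$. {\it In \S\S\,1--3, the constants implied by $O(\cdot)$ depend only on $C$ and $\msL$.}

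For $a = (a_{v,i}) \in \mbZ^I$, we denote by $E(a)$ the vector bundle on $C$ with generic fiber $K^N$ which equals $\mcO_C^{N}$ outside $S$, and whose stalk at $v \in S$ is
\begin{equation} \label{stalk}
\{ x \in K^N \mid v(L_{v,i}(x)) \geq -a_{v,i} \ \text{for all } i \}.
\end{equation}
For $a \in \mbR^I$, we set $E(a) := E(\lfloor a \rfloor)$, the integer part being taken in each coordinate. Since $E(a) \subseteq E(b) \otimes \mcO(\lceil |a-b| \rceil D)$, we have
\begin{equation} \label{lip}
|\mu_i(E(a)) - \mu_i(E(b))| \leq (|a-b|+1) \deg D.
\end{equation}

\begin{lemma} \label{split}
There exist a split system $\msL'$ of rank $N$ on a curve over a finite extension of $k$, a linear map $\iota : \mbR^I \to \mbR^{I'}$ with integer coefficients, and an integer $\epsilon \geq 1$ such that
\[
\mu_i(E'(\iota a)) = \epsilon \cdot \mu_i(E(a))
\]
for all $i$ and all $a \in \mbZ^I$. Here, $I'$ and $E'$ are associated to $\msL'$.
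\end{lemma}
\begin{proof}
The extension $K_v/K$ is separable, so the entries of the $A_v$ are separable over $K$. Choose a finite Galois extension $K'/K$ in which their minimal polynomials split. After enlarging its constant field $k'$, we may assume that all places above $S$ have degree one over $k'$. For a place $v'$ above $v \in S$, the image $A_{v'}$ of $A_v$ under $K_v \subseteq K'_{v'}$ has entries in $K'$. These matrices form a split system.

Let $(\iota a)_{v',i}$ be the product of $a_{v,i}$ and the ramification index of $v'/v$. Then $E'(\iota a)$ is the pull-back of $E(a)$, and the assertion holds with $\epsilon = [K' : Kk']$.
\end{proof}

\subsection{Bundles with constant coefficients}
Suppose that $\msL$ is split. Let $\Omega$ be a second copy of the field $K$, and denote by $c \mapsto \overline{c}$ the identification $K \to \Omega$. We consider the curve
\[
C_\Omega := C \times_k \mathrm{Spec}(\Omega)
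\]
over $\Omega$, whose function field is $\mbK := \mathrm{Frac}(\Omega \otimes_k K)$. The elements of $S$ give rational points of $C_\Omega$, and $\overline{A}_v \in \mathrm{GL}_N(\Omega)$ is a matrix of {\it constants} on this curve.

We define the vector bundle $\mcE(a)$ on $C_\Omega$ in the same way as $E(a)$, with $K$ and $L_{v,i}$ in \eqref{stalk} replaced by $\mbK$ and $\overline{L}_{v,i}$. Its degree, its slopes, and $h^0(\mcE(a))$ are taken over $\Omega$. The inequality \eqref{lip} holds for $\mcE$ as well.

\section{Asymptotic behavior of the slopes}

This section is devoted to Theorem \ref{TC}, (i). In \S\S\,\ref{SSsections}--\ref{SSslopes}, the system $\msL$ is assumed to be split, and $Q$ denotes an arbitrary element of $\{1, q, q^2, \dots\}$.

\subsection{Comparison of global sections} \label{SSsections}
The essential feature of the following estimate is its uniformity in both $a$ and $Q$.

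\begin{prop} \label{sections}
For $a \in \mbZ^I$, we have
\[
h^0(E(Qa)) = Q \cdot h^0(\mcE(a)) + O(Q + |a|).
\]
\end{prop}
\begin{proof}
Fix a point $o \in S$, a uniformizer $z_v$ at each $v \in S$, and an effective divisor $G$ such that all entries of the $A_v$ belong to $H^0(\mcO(G))$. We set $m := |a|$ and $V := H^0(C, \mcO(mD))^{N}$, so that $\dim V = Nm \deg D + O(1)$. Each $u \in V$ has an expansion at $v \in S$ of the form
\[
u = \sum_{l \geq -m} [u]_{v,l} \, z_v^l, \qquad [u]_{v,l} \in k^N.
\]

First, we describe $h^0(\mcE(a))$. Let $J$ be the set of triples $(v,i,l)$ with $(v,i) \in I$ and $-m \leq l < -a_{v,i}$; note that $\sharp J = O(m)$. Consider the $K$-linear map
\[
M : K \otimes_k V \to K^J, \qquad b \otimes u \mapsto \bigl( b \cdot L_{v,i}([u]_{v,l}) \bigr)_{(v,i,l) \in J},
\]
and denote its rank by $\rho$. Since $\overline{A}_v$ is an invertible constant matrix, every global section of $\mcE(a)$ lies in $\Omega \otimes_k V$. The conditions at $S$ say precisely that it lies in the kernel of $\overline{M}$. Hence
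\[
h^0(\mcE(a)) = \dim V - \rho.
\]

Next, we set $\Delta := (Q-1)o + G$ and
\[
B := H^0(\mcO((Q-1)o)), \qquad B^+ := H^0(\mcO(\Delta)).
\]
Then $\dim B = Q + O(1)$ and $\dim B^+ \leq \dim B + \deg G$, and $M$ maps $B \otimes V$ into $(B^+)^J$. Write $M$ as a matrix with respect to a basis of $V$. It has $\rho$ columns that are independent over $K$, and it has $\rho$ rows whose values determine those of all other rows. Therefore
\[
\rho \dim B \leq \dim_k M(B \otimes V) \leq \rho \dim B^+.
\]
Since $\rho = O(m)$, the kernel $Y_0$ of $M$ on $B \otimes V$ satisfies
\begin{equation} \label{Y0}
\dim Y_0 = Q \cdot h^0(\mcE(a)) + O(m+1).
\end{equation}

Now, consider the $k$-linear map
\[
\varphi : B \otimes_k V \to K^N, \qquad b \otimes u \mapsto b \cdot u^Q,
\]
where the power is taken in each coordinate. The space $B$ has a basis whose valuations at $o$ are distinct modulo $Q$. Such a basis is independent over the field of $Q$-th powers, so $\varphi$ is injective. For $y = \sum_\alpha b_\alpha \otimes u_\alpha$, the vector $\varphi(y)$ is regular outside $S$, and we have in $K_v$ the equality
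\begin{equation} \label{expand}
L_{v,i}(\varphi(y)) = \sum_{l \geq -m} y_{v,i,l} \, z_v^{Ql}, \qquad y_{v,i,l} := \sum_\alpha b_\alpha L_{v,i}([u_\alpha]_{v,l}) \in B^+.
\end{equation}
The elements $y_{v,i,l}$ indexed by $J$ are the coordinates of $M(y)$. Let $\Delta_v$ be the multiplicity of $\Delta$ at $v$, so that $v(y_{v,i,l}) \geq -\Delta_v$. We set
\[
E^+ := E(Qa) \otimes \mcO\Bigl(\sum_{v \in S} \Delta_v v\Bigr), \qquad Y := \varphi^{-1}(H^0(E^+)).
\]
By \eqref{expand}, we have $Y_0 \subseteq Y$.

We claim that
\begin{equation} \label{YY0}
\dim Y - \dim Y_0 \leq \sharp J \cdot \deg G = O(m).
\end{equation}
Indeed, let $y \in Y$ and $(v,i,l) \in J$, and suppose that $y_{v,i,l'} = 0$ for all $l' < l$. Since $l+1 \leq -a_{v,i}$, the left-hand side of \eqref{expand} has valuation $\geq Q(l+1) - \Delta_v$. So does each term of index $>l$. It follows that $v(y_{v,i,l}) \geq Q - \Delta_v$, i.e.,
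\[
y_{v,i,l} \in H^0(\mcO(\Delta - Qv)).
\]
The divisor $\Delta - Qv$ has degree $\deg G - 1$, so this space has dimension $\leq \deg G$. Thus, if we impose on $Y$ the equations $y_{v,i,l} = 0$ in increasing order of $l$, each of them lowers the dimension by at most $\deg G$. This proves the claim.

Finally, there is an integer $c$, depending only on $G$ and the matrices $A_v^{-1}$, such that both $H^0(E^+)$ and the image of $\varphi$ are contained in
\[
H^0(\mcO((Qm+Q+c)D))^N.
\]
This space has dimension $NQm \deg D + O(Q)$, while the image of $\varphi$ has dimension $NQm \deg D + O(Q+m)$. Hence $\varphi(Y)$ has codimension $O(Q+m)$ in $H^0(E^+)$. Also, $E^+/E(Qa)$ has length $O(Q)$. We obtain $h^0(E(Qa)) = \dim Y + O(Q+m)$, and the assertion follows from \eqref{Y0} and \eqref{YY0}.
\end{proof}

\subsection{Comparison of slopes} \label{SSslopes}

\begin{cor} \label{compare}
For $a \in \mbR^I$ and $1 \leq i \leq N$, we have
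\[
\mu_i(E(Qa)) = Q \cdot \mu_i(\mcE(a)) + O(Q + |a|).
\]
\end{cor}
\begin{proof}
By \eqref{lip}, we may assume that $a \in \mbZ^I$. Set $\alpha_i := \mu_i(\mcE(a))$ and $\beta_i := \mu_i(E(Qa))/Q$. Again by \eqref{lip}, these numbers lie in $[-t_0, t_0]$ for an integer $t_0 = O(|a|+1)$. Let us write
\[
f_\alpha(t) := \sum_i \max\{\alpha_i - t, 0\}, \qquad f_\beta(t) := \sum_i \max\{\beta_i - t, 0\}.
\]
Subtracting an integer $t$ from $a_{o,1}, \dots, a_{o,N}$ twists $\mcE(a)$ by $-to$ and twists $E(Qa)$ by $-Qto$. Hence, Lemma \ref{slopes}, (i), and Proposition \ref{sections} give
\[
f_\alpha(t) - f_\beta(t) = O(1 + |a|/Q)
\]
for all integers $t \in [-t_0, t_0]$. Both functions are $N$-Lipschitz, so the same holds for real $t \in [-t_0, t_0]$. On the other hand,
\[
\alpha_1 + \cdots + \alpha_j = \min_{|t| \leq t_0} \bigl( jt + f_\alpha(t) \bigr),
\]
the minimum being attained at $t = \alpha_j$, and similarly for $\beta$. Thus the partial sums of the $\alpha_i$ and of the $\beta_i$ differ by $O(1+|a|/Q)$. The assertion follows by subtracting consecutive partial sums.
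\end{proof}

\subsection{Limit slopes}

\begin{thm}[cf. Theorem \ref{TC}, (i)] \label{limit}
Let $\msL$ be an algebraic system. There exist a power $q_0>1$ of $q$ and Lipschitz functions $\Lambda_1 \geq \cdots \geq \Lambda_N$ on $\mbR^I$ such that
\[
\Lambda_i(q_0 a) = q_0 \Lambda_i(a), \qquad \mu_i(E(a)) = \Lambda_i(a) + O\bigl(1 + \sqrt{|a|}\bigr).
\]
If $\msL$ is split, then we may take $q_0 = q$, and we have
\begin{equation} \label{bounded}
\Lambda_i(a) = \lim_{\nu \to \infty} q^{-\nu} \mu_i(\mcE(q^\nu a)) = \mu_i(\mcE(a)) + O(1).
\end{equation}
\end{thm}
\begin{proof}
Suppose first that $\msL$ is split, and let $Q$ and $Q'$ be powers of $q$. Applying Corollary \ref{compare} to $E(QQ'a)$ in two ways, we obtain
\[
Q' \mu_i(\mcE(Qa)) + O(Q' + Q|a|) = QQ' \mu_i(\mcE(a)) + O(QQ' + |a|).
\]
Divide by $QQ'$ and let $Q' \to \infty$. The result is
\[
Q^{-1}\mu_i(\mcE(Qa)) = \mu_i(\mcE(a)) + O(1),
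\]
uniformly in $a$ and $Q$. Replacing $a$ by $q^\nu a$, we see that the sequence in \eqref{bounded} is a Cauchy sequence. Its limit $\Lambda_i(a)$ satisfies \eqref{bounded} and $\Lambda_i(qa) = q\Lambda_i(a)$, and is Lipschitz by \eqref{lip}.

Given $a$, choose a power $Q$ of $q$ with $Q \leq 1 + \sqrt{|a|} < qQ$. Corollary \ref{compare} and \eqref{bounded}, applied to $a/Q$, yield
\[
\mu_i(E(a)) = Q\Lambda_i(a/Q) + O(Q + |a|/Q) = \Lambda_i(a) + O\bigl(1+\sqrt{|a|}\bigr).
\]

For a general system, take $\msL'$ as in Lemma \ref{split}, and let $\Lambda'_i$ be the functions associated to it. By \eqref{lip}, the functions $\Lambda_i(a) := \epsilon^{-1}\Lambda'_i(\iota a)$ have the required properties with $q_0 = \sharp k'$.
\end{proof}

\section{Rationality properties of the limit slopes}

In this section, we prove Theorem \ref{TC}, (ii), and examine the extremal values of the limit slopes along rays. We write
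\[
\Pi_j := \Lambda_1 + \cdots + \Lambda_j \qquad (0 \leq j \leq N).
\]
A computation of $\deg E(a)$ shows that $\Pi_N(a) = \sum_{v,i} \deg(v) \, a_{v,i}$. For $0<j<N$, let $U_j$ be the open set $\{\Lambda_j > \Lambda_{j+1}\}$, and set $U_0 = U_N := \mbR^I$.

\subsection{Degree functions}

\begin{defi}
A function on $\mbR^I$ is called {\bf polyhedral} if it is the minimum of finitely many affine functions with rational coefficients.
\end{defi}

Suppose that $\msL$ is split. Let $W \subseteq \mbK^N$ be a subspace of dimension $j$, and let $x \in \bigwedge^j \mbK^N$ generate $\bigwedge^j W$. Denote by $x_J$ (resp., $x_{v,J}$) the coordinates of $x$ (resp., of $(\bigwedge^j \overline{A}_v)x$), where $J$ runs over the $j$-element subsets of $\{1, \dots, N\}$. We set
\[
d_W(a) := \sum_{u \notin S} \deg(u) \min_J u(x_J) + \sum_{v \in S} \min_J \Bigl( v(x_{v,J}) + \sum_{i \in J} a_{v,i} \Bigr),
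\]
where $u$ runs over closed points of $C_\Omega$. This function is polyhedral, with Lipschitz constant at most $N \deg D$. For $a \in \mbZ^I$, it is the degree of the subbundle of $\mcE(a)$ with generic fiber $W$. For real $a$, it differs from that degree by $O(1)$, uniformly in $W$.

Let $\Phi$ be the $\Omega$-algebra endomorphism of $\mbK$ given on $K$ by $f \mapsto f^q$. It defines an endomorphism of $C_\Omega$ of degree $q$, under which each $v \in S$ pulls back to $qv$. Write $\Phi W$ for the $\mbK$-span of $\Phi(W)$. Since $\Phi$ fixes the matrices $\overline{A}_v$, we have
\begin{equation} \label{frob}
d_{\Phi W}(qa) = q \cdot d_W(a).
\end{equation}

\begin{thm}[cf. Theorem \ref{TC}, (ii)] \label{polyhedral}
Let $\msL$ be an algebraic system and $U$ a connected component of $U_j$. Then there exists a polyhedral function $\psi$ such that $\psi \leq \Pi_j$ on $\mbR^I$ and $\psi = \Pi_j$ on $U$.
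\end{thm}
\begin{proof}
We may assume that $0<j<N$. Since $\Lambda_i = \epsilon^{-1}\Lambda'_i \circ \iota$, we may also assume that $\msL$ is split. Let us take $a \in U$, and set $\gamma := \Lambda_j(a) - \Lambda_{j+1}(a) > 0$. By \eqref{bounded}, the $j$-th and $(j+1)$-st slopes of $\mcE(q^\nu a)$ differ by $q^\nu \gamma + O(1)$. Thus, for large $\nu$, its Harder--Narasimhan filtration has a step of rank $j$. Denote the generic fiber of this step by $W_\nu$. Then
\begin{equation} \label{Wnu}
d_{W_\nu}(q^\nu a) = q^\nu \Pi_j(a) + O(1).
\end{equation}
By \eqref{frob}, the subspace $\Phi W_\nu$ defines a subbundle of $\mcE(q^{\nu+1}a)$ of degree $\sigma_j(\mcE(q^{\nu+1}a)) + O(1)$. Lemma \ref{slopes}, (ii), therefore forces $\Phi W_\nu = W_{\nu+1}$ for large $\nu$. It follows that the polyhedral function
\[
\psi_a(b) := q^{-\nu} d_{W_\nu}(q^\nu b)
\]
is independent of $\nu$ for large $\nu$. Let $\nu \to \infty$. The inequality $d_{W_\nu}(q^\nu b) \leq \sigma_j(\mcE(q^\nu b)) + O(1)$ gives $\psi_a \leq \Pi_j$, and \eqref{Wnu} gives $\psi_a(a) = \Pi_j(a)$.

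It remains to show that the function $\psi_a$ does not depend on $a \in U$. Let $|a'-a| \leq \eta$. By the Lipschitz bounds, $W_\nu$ defines a subbundle of $\mcE(q^\nu a')$ of degree $\sigma_j(\mcE(q^\nu a')) + O(q^\nu \eta + 1)$. The $j$-th and $(j+1)$-st slopes of this bundle differ by $q^\nu \gamma + O(q^\nu \eta + 1)$. If $\eta$ is small compared with $\gamma$, then Lemma \ref{slopes}, (ii), shows that $W_\nu$ also gives the step of rank $j$ of $\mcE(q^\nu a')$ for all large $\nu$. Hence $\psi_{a'} = \psi_a$. The connectedness of $U$ now implies the assertion.
\end{proof}

\begin{cor} \label{support}
For every $j$ and every $a \in \mbR^I$, there exists a polyhedral function $\psi \leq \Pi_j$ with $\psi(a) = \Pi_j(a)$. In particular, each $\Lambda_i$ takes rational values on $\mbQ^I$.
\end{cor}
\begin{proof}
Choose the largest $j' \leq j$ and the smallest $j'' \geq j$ with $a \in U_{j'} \cap U_{j''}$. Write $j = \tau j' + (1-\tau)j''$ with $\tau \in \mbQ \cap [0,1]$. Since $\Pi_j$ is concave in the index $j$, we have $\tau \Pi_{j'} + (1-\tau)\Pi_{j''} \leq \Pi_j$. Equality holds at $a$ by the choice of $j'$ and $j''$. It suffices to take the same combination of the two functions given by Theorem \ref{polyhedral}.
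\end{proof}

\subsection{Extremal values along a ray}
Let us fix $b \in \mbQ^I$. The function $s \mapsto \Pi_j(sb)/s$ on $\mbR_{>0}$ is continuous and invariant under $s \mapsto q_0 s$, so it attains its maximum and its minimum. We shall use the remark that, for a polyhedral function $\psi$, the function $s \mapsto \psi(sb)$ is affine with rational coefficients near each irrational point.

\begin{prop} \label{extremal}
\begin{itemize}
\item[(i)] For every $j$, the maximum of $\Pi_j(sb)/s$ is rational.
\item[(ii)] If $N=3$, then the minimum of $\Lambda_1(sb)/s$ is rational.
\end{itemize}
\end{prop}
\begin{proof}
Let $\theta$ be the value in question, attained at $s_0$, and suppose that $\theta$ is irrational. Then $s_0$ is irrational by Corollary \ref{support}.

In case (i), take $\psi$ as in Corollary \ref{support} for the point $s_0 b$. Near $s_0$, we have $\psi(sb) = \alpha s + \beta \leq \theta s$ with $\alpha, \beta \in \mbQ$, and equality holds at $s_0$. Hence $\theta = \alpha$, which is a contradiction.

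In case (ii), let $j$ be the largest index with $\Lambda_j(s_0 b) = \Lambda_1(s_0 b)$. Then $s_0 b \in U_j$. By Theorem \ref{polyhedral}, we have $\Pi_j(sb)/j = \alpha s + \beta$ near $s_0$, with $\alpha, \beta \in \mbQ$ and $\alpha s_0 + \beta = \theta s_0$. Since $\alpha \neq \theta$, there is an open interval $U$ with endpoint $s_0$ on which
\begin{equation} \label{strict}
\Pi_j(sb)/j = \alpha s + \beta < \theta s \leq \Lambda_1(sb).
\end{equation}
This excludes $j=1$. The case $j=3$ is also excluded, because $\Pi_3$ is linear and this would give $\theta = \alpha$. Thus $j=2$, and \eqref{strict} shows that $sb \in U_1$ for all $s \in U$. By Theorem \ref{polyhedral}, there is one polyhedral function $\psi$ with $\Lambda_1(sb) = \psi(sb)$ on $U$, and hence also at $s_0$. Near $s_0$, both $\psi(sb)$ and $\alpha s + \beta$ are affine with rational coefficients. They agree at the irrational point $s_0$, so they coincide. This contradicts \eqref{strict}.
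\end{proof}

\section{Exponents of algebraic matrices}

We now specialize the preceding results to $K = k(T)$ and prove Theorem \ref{TB}.

\subsection{Rationality of the exponents}

\begin{thm}[cf. Theorem \ref{TB}] \label{matrix}
Let $\Theta$ be an $m \times l$ matrix of algebraic Laurent series. Then the following assertions hold:
\begin{itemize}
\item[(i)] $\omega(\Theta) \in \mbQ \cup \{\infty\}$.
\item[(ii)] If $l+m = 3$, then $\widehat{\omega}(\Theta) \in \mbQ \cup \{\infty\}$.
\item[(iii)] If $\omega(\Theta) < \infty$, then there exists $c>0$ such that every nonzero $x \in k[T]^l$ satisfies
\[
-\log_q \|\Theta x\| \leq \omega(\Theta) \deg x + c\sqrt{1+\deg x}.
\]
\end{itemize}
\end{thm}
\begin{proof}
Consider the system of rank $N = l+m$ on $\mbP^1$ with $S = \{\infty\}$, whose linear forms are the coordinates of $(x, \Theta x - y)$. Let $b$ be the vector with $l$ entries $0$ followed by $m$ entries $-1$. For $s>0$, we set
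\[
\lambda(s) := \min_{(x,y) \in k[T]^N \setminus \{0\}} \max\{ \deg x, \ \deg(\Theta x - y) + s \}.
\]
For integers $s$ and $h$, we have $\lambda(s) \leq h$ if and only if $E(sb) \otimes \mcO(h \cdot \infty)$ has a nonzero section. Every bundle on $\mbP^1$ is a direct sum of line bundles, so $\lambda(s) = -\mu_1(E(sb))$ for integral $s$. Hence $0 \leq \lambda(s) \leq ms/N + O(1)$, and Theorem \ref{limit} gives
\begin{equation} \label{lambda}
\lambda(s) = -\Lambda_1(sb) + O(1+\sqrt{s}).
\end{equation}

For $0<\tau<1$, the inequality $\lambda(s) \leq \tau s$ is equivalent to the solvability of \eqref{system} with $H = q^{\tau s}$ and $\omega = \tau^{-1}-1$. Therefore
\begin{align*}
\frac{1}{1+\omega(\Theta)} &= \liminf_{s \to \infty} \frac{\lambda(s)}{s} = -\max_{s>0} \frac{\Lambda_1(sb)}{s}, \\
\frac{1}{1+\widehat{\omega}(\Theta)} &= \limsup_{s \to \infty} \frac{\lambda(s)}{s} = -\min_{s>0} \frac{\Lambda_1(sb)}{s}.
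\end{align*}
Assertions (i) and (ii) follow from Proposition \ref{extremal}.

Suppose that $\omega := \omega(\Theta)$ is finite. For $x \neq 0$, we then have $\|\Theta x\| = q^{-u}$ with an integer $u \geq 1$. Set $h := \deg x$ and $s := h+u$. Then $\lambda(s) \leq h$, so \eqref{lambda} gives $s \leq (1+\omega)h + O(\sqrt{s})$. It follows first that $s = O(h+1)$, and then that $u \leq \omega h + O(\sqrt{h+1})$. This proves (iii).
\end{proof}

\subsection{Mahler's exponents}

\begin{cor} \label{wnrational}
Let $\xi$ be an algebraic Laurent series of degree $d$. If $d \leq n+1$, then $w_n(\xi) = d-1$. If $d \geq n+1$, then $w_n(\xi)$ is a rational number in $[n, d-1]$.
\end{cor}
\begin{proof}
Liouville's inequality gives $w_n(\xi) \leq d-1$ (cf.~\cite[\S\,3]{Oot}), and the box principle gives $w_n(\xi) \geq \min\{n, d-1\}$. Suppose that $d>n$. For a nonconstant polynomial $P$ with $|P(\xi)|<1$, omitting the constant term changes $H(P)$ by a bounded factor. Hence $w_n(\xi) = \omega(\Theta)$ for the row $\Theta = (\xi, \dots, \xi^n)$, and Theorem \ref{matrix}, (i), applies.
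\end{proof}

\begin{rema} \label{optimal}
\begin{itemize}
\item[(i)] Let $r \geq 3$ be a power of $q$, and consider Mahler's series $\xi = \sum_{j \geq 0} T^{-r^j}$. We have $\omega(\xi) = r-1$ (cf.~\cite{Mah}), while $\widehat{\omega}(\xi) = 1$, as for every irrational series. Thus $\Lambda_1(sb)/s$ oscillates between $-1/2$ and $-1/r$.
\item[(ii)] Let $\xi \in \mbF_3(\!(T^{-1})\!)$ be the root of $X^4+X^2-TX+1$, whose continued fraction was found in \cite{BuRo}. A. Lasjaunias proved that $w_1(\xi) = 1$, and that for some $c>0$ the inequality
\[
|\xi - y/x| \leq |x|^{-2-c/\sqrt{\deg x}}
\]
has infinitely many solutions (cf.~\cite{Las}). The first fact and $\Lambda_1 \geq \Pi_2/2$ give $\Lambda_1(sb) = -s/2$. The second gives $\lambda(2h + c\sqrt{h}) \leq h$ for infinitely many $h$. Hence the square roots in Theorems \ref{TB} and \ref{TC} are of optimal order.
\end{itemize}
\end{rema}

\section{Algebraic series with a prescribed exponent}

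This section constructs an algebraic series with $w_n = w$ for each rational number $w>n$. Its expansion has gaps of ratio $w+1$, and its coefficients between the gaps are chosen generically. Theorem \ref{TA} is deduced at the end.

Let us fix $n$ and $w$, and set
\[
\delta := \frac{(w-n)^2}{w+1}.
\]
We also fix a positive integer $d$ such that
\begin{equation} \label{choiced}
e := (w+1)d \in \mbZ, \qquad (w+1-\delta)(1+1/d)^2 \leq w+1.
\end{equation}
Write $z := T^{-1}$, and let $F$ be an algebraic closure of $k(z)$. For a new variable $Z$, we set
\[
\mcP_n(h) := \{ P \in F[Z,X] \mid \deg_X P \leq n, \ \deg_Z P < h \}.
\]
This space is understood to be zero if $n<0$ or $h \leq 0$. The notation $P(\Xi)$ means that $\Xi$ is substituted for $X$.

\subsection{Power series with one gap}

\begin{lemma} \label{toric}
Let $2e \geq g_0 \geq \cdots \geq g_{m-1} > 0$ be integers. Let $\gamma$ be an integer with $\gamma \geq \sum_j g_j$ and $\gamma \geq je+g_j$ for all $j$. Then there exists $\eta \in F[Z]$ such that the polynomials
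\[
Z^{je+u}\eta^j \qquad (0 \leq j < m, \ 0 \leq u < g_j)
\]
are linearly independent modulo $Z^\gamma$.
\end{lemma}
\begin{proof}
Consider the intervals of integers $I_j := [je, je+g_j) \subseteq [0,\gamma)$. Since $g_j \leq 2e$, only consecutive intervals can meet. Let $\mathsf{A}$ be the set of integers lying in two intervals, and $\mathsf{B}$ the set of integers in $[0,\gamma)$ lying in none. Then
\[
\sharp \mathsf{B} = \gamma - \sum_j g_j + \sharp \mathsf{A} \geq \sharp \mathsf{A}.
\]
If $l \in I_j \cap I_{j+1}$, then $g_0 \geq \cdots \geq g_j > e$, so the intervals cover $[0,l]$. Thus every element of $\mathsf{B}$ exceeds every element of $\mathsf{A}$.

We take $\eta = 1 + \varepsilon \zeta$, where $\varepsilon \in F^\times$ and $\zeta = \sum_{i=1}^{\gamma} \zeta_i Z^i$. For each $l \in I_j \cap I_{j+1}$, replace $Z^l\eta^{j+1}$ by
\[
\varepsilon^{-1} Z^l(\eta^{j+1} - \eta^j) = Z^l \eta^j \zeta.
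\]
This does not change the span. At $\varepsilon = 0$, the new family consists of the $Z^l$ with $l \in \bigcup_j I_j$ and the $Z^l\zeta$ with $l \in \mathsf{A}$. It is independent modulo $Z^\gamma$ provided that the matrix $(\zeta_{l'-l})_{l' \in \mathsf{B},\, l \in \mathsf{A}}$ has rank $\sharp \mathsf{A}$.

Every minor of this matrix is a nonzero polynomial in the $\zeta_i$, in any characteristic. Indeed, among the bijections $l \mapsto l'$ from its columns to its rows, the order-reversing one is the unique one maximizing $\sum (l'-l)^2$. The corresponding monomial therefore occurs exactly once in the determinant. Hence a general $\zeta$, followed by a general $\varepsilon$, has the required property.
\end{proof}

\begin{prop} \label{arc}
Let $h$ be an integer with $1 \leq h \leq e$, and set $m := \lceil (n+1)h/e \rceil$, so that $1 \leq m \leq n+1$. There exist an integer $\gamma$ and polynomials $r, Y \in F[Z]$ satisfying the following conditions:
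\begin{itemize}
\item[(a)] $\gamma \leq me$ and $\gamma \leq (w+1-\delta)h$;
\item[(b)] $r(0)=0$, $\deg r = d$, $Z^e \mid Y$, and $\deg Y < (n+1)e$;
\item[(c)] every $P \in \mcP_n(h)$ with $P(r+Y) \equiv 0 \bmod Z^\gamma$ is divisible by $(X-r)^m$.
\end{itemize}
\end{prop}
\begin{proof}
For $0 \leq j < m$, we have $je < (n+1)h$, and hence
\[
h_j := h - jd > \frac{w-n}{w+1}\, h > 0.
\]
We set
\[
g_j := h_j + (n-j)\min\{d, h_j\}, \qquad \gamma := \max\Bigl\{ (n+1)h, \ \max_{j<m}(je+g_j) \Bigr\}.
\]
The $g_j$ are positive and nonincreasing, and $g_0 \leq h+nd \leq 2e$.

First, we verify (a). We have $\delta \leq w-n$ and
\[
je + g_j \leq (w+1)jd + (n+1)h_j = (w+1)h - (w-n)h_j \leq (w+1-\delta)h,
\]
which gives the second inequality. Since $(n+1)h \leq me$ and $g_j \leq 2e$, the first reduces to $g_{m-1} \leq e$. Now $g_{m-1} \leq h + (n+2-2m)d$. If $n+2-2m \leq 0$, this is at most $h \leq e$. Otherwise, the bounds $h \leq me/(n+1)$ and $d \leq e/(n+1)$ show that it is at most $(n+2-m)e/(n+1) \leq e$.

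Next, we choose $r$. For $r$ of degree $d$, the multiples of $(X-r)^j$ in $\mcP_n(h)$ form the subspace $(X-r)^j \mcP_{n-j}(h_j)$. The assignment $(X-r)^j P \mapsto P(r)$ identifies its quotient by the multiples of $(X-r)^{j+1}$ with
\[
G_j := \{ P(r) \mid P \in \mcP_{n-j}(h_j) \} \subseteq F[Z].
\]
We claim that, for a general $r$ of degree $d$ with $r(0)=0$, the space $G_j$ has a basis whose orders at $Z=0$ are $0, 1, \dots, g_j-1$. If $h_j \geq d$, a consideration of degrees shows that $G_j$ consists of all polynomials of degree $<g_j$. If $h_j<d$, then $g_j = \dim \mcP_{n-j}(h_j)$, and the evaluation map $\mcP_{n-j}(h_j) \to F[Z]/(Z^{g_j})$ is bijective for $r = Z^{h_j}$. It is therefore bijective for a general $r$, as claimed.

Let us fix such an $r$, and choose $P_{j,u} \in \mcP_{n-j}(h_j)$ with
\[
P_{j,u}(r) \equiv Z^u \bmod Z^{u+1} \qquad (0 \leq j<m, \ 0 \leq u<g_j).
\]
The polynomials $(X-r)^jP_{j,u}$ form a basis of $\mcP_n(h)$ modulo the multiples of $(X-r)^m$. In particular, $\sum_j g_j \leq (n+1)h \leq \gamma$, so Lemma \ref{toric} provides a polynomial $\eta$.

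Finally, we choose $Y$ of the form $\varepsilon Z^e \eta(Z/\tau)$ with $\varepsilon, \tau \in F^\times$. Substitute $r+Y$ into $(X-r)^jP_{j,u}$, divide by $\varepsilon^j$, and set $\varepsilon = 0$. The result is $Z^{je}\eta(Z/\tau)^jP_{j,u}(r)$. Then replace $Z$ by $\tau Z$, divide by $\tau^{je+u}$, and set $\tau=0$. The result is $Z^{je+u}\eta^j$. Linear independence is an open condition. Hence, for a general $\tau$ and then a general $\varepsilon$, the values at $r+Y$ of the above basis are independent modulo $Z^\gamma$. The values of the multiples of $(X-r)^m$ vanish modulo $Z^\gamma$ by (a), so we obtain (c). Truncating $Y$ modulo $Z^\gamma$ gives (b).
\end{proof}

\subsection{Power series with recurring gaps}
Let us set $R_0 := n(n+1)e$, and fix a power $R$ of $q$ with
\begin{equation} \label{choiceR}
R \geq (d+1)(R_0+n+2).
\end{equation}
For a vector $\bc = (c_i)_{e \leq i \leq Rd}$ with entries in $F$, we define
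\[
\rho_\bc(Z) := \sum_{i=e}^{Rd} c_i Z^i, \qquad \Xi_\bc(Z) := \sum_{j \geq 0} \rho_\bc(Z^{R^j}) \in F[\![Z]\!].
\]

\begin{prop} \label{generic}
There exists a vector $\bc$ of nonzero elements of $k[z]$ with the following property: if $1 \leq h \leq Rd$ and $P \in \mcP_n((R-R_0)h)$ satisfies
\[
\ord_Z P(\Xi_\bc) \geq \lfloor (w+1-\delta)Rh \rfloor,
\]
then $P(\rho_\bc) = 0$.
\end{prop}
\begin{proof}
The subset $k[z] \setminus \{0\}$ of $F$ is infinite, and there are finitely many $h$. Thus it suffices to prove, for each $h$, that the property holds on a nonempty Zariski open set of vectors $\bc$. Write $H := (R-R_0)h$.

Suppose first that $h>e$. For $\rho_\bc = Z^h$, we have $\Xi_\bc \equiv Z^h + Z^{Rh}$ modulo $Z^{(n+1)Rh}$. If $P \in \mcP_n(H)$ is nonzero, then $P(X+Z^h)$ is a nonzero element of $\mcP_n(Rh)$. Its value at $X = Z^{Rh}$ is a nonzero polynomial of degree $<(n+1)Rh$. Hence the map $P \mapsto P(\Xi_\bc) \bmod Z^{(n+1)Rh}$ is injective for this $\bc$, and therefore on an open set. This suffices, because $n+1 \leq w+1-\delta$.

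Suppose next that $h \leq e$, and take $m$, $\gamma$, $r$, $Y$ as in Proposition \ref{arc}. For every $\bc$, we have $\deg \rho_\bc \leq Rd$ and $\ord_Z(\Xi_\bc - \rho_\bc) \geq Re$. Hence the kernel of the map
\begin{equation} \label{eval}
\mcP_n(H) \to F[Z]/(Z^{R\gamma}), \qquad P \mapsto P(\Xi_\bc),
\end{equation}
contains $(X-\rho_\bc)^m \mcP_{n-m}(H-mRd)$. The dimension of this subspace does not depend on $\bc$, so it equals the kernel on an open set. Since $R\gamma \leq \lfloor (w+1-\delta)Rh \rfloor$, it remains to show that this open set is nonempty.

Take $\rho_\bc = Y(Z) + r(Z^R)$. This polynomial is divisible by $Z^e$ and has degree $Rd$. Since $\gamma \leq (n+1)e \leq R$, we have
\[
\Xi_\bc \equiv Y(Z) + (r+Y)(Z^R) \mod Z^{R\gamma}.
\]
Let $P$ lie in the kernel of \eqref{eval}. Since $n \deg Y < R_0$, we have $P(X+Y(Z)) \in \mcP_n(Rh)$. Thus we can write
\[
P(X+Y(Z)) = \sum_{u=0}^{R-1} Z^u P_u(Z^R, X), \qquad P_u \in \mcP_n(h).
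\]
Substitute $X = (r+Y)(Z^R)$ and separate the exponents according to their classes modulo $R$. This gives $P_u(r+Y) \equiv 0 \bmod Z^\gamma$ for every $u$. By Proposition \ref{arc}, (c), each $P_u$ is divisible by $(X-r)^m$. Hence $P$ is divisible by $(X-\rho_\bc)^m$, as required.
\end{proof}

\subsection{The set of values of $w_n$}

\begin{thm} \label{realize}
For every rational number $w>n$, there exists an algebraic Laurent series $\xi$ over $k$ such that $w_i(\xi) = w_i^*(\xi) = w$ for $i = 1, \dots, n$.
\end{thm}
\begin{proof}
Take $\bc$ as in Proposition \ref{generic}, and set $\kappa := \max_i \deg_z c_i$. In what follows, substitutions for $Z$ leave the coefficients $c_i \in k[z]$ unchanged, and $\ord$ denotes the order at $z=0$. We define
\[
\xi := \Xi_\bc(z) = \sum_{i=e}^{Rd} c_i \sum_{j \geq 0} z^{iR^j}, \qquad r_j := \sum_{\nu<j} \rho_\bc(z^{R^\nu}) \in k[z].
\]
The inner sum with index $i$ is a root of $X^R - X + z^i$, so $\xi$ is algebraic. For large $j$, we have
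\begin{equation} \label{trunc}
R^jd \leq \deg_z r_j \leq R^jd + \kappa, \qquad \ord(\xi - r_j) = R^je + \ord c_e.
\end{equation}
The polynomials $T^{\deg_z r_j}(X - r_j) \in k[T][X]$ therefore show that
\[
w_1(\xi) \geq e/d - 1 = w.
\]

We claim that, {\it if $P \in k[z,X]$ has $\deg_X P \leq n$, if $t := \deg_z P$ is sufficiently large, and if $\ord P(\xi) \geq (w+1)t$, then $P$ vanishes at one of the $r_j$.}

To prove this, consider the integers $hR^{j+1}$ with $d \leq h \leq Rd$ and $j \geq 0$. The ratio of two consecutive ones is at most $1+1/d$. Thus we can choose such an integer $u = hR^{j+1}$ with
\[
(1+1/d)\,t \leq u \leq (1+1/d)^2\, t.
\]
Set $Q := R^j$ and $H := (R-R_0)h$. Note that $Q \to \infty$ as $t \to \infty$, while $H$ remains bounded. Since $Q \leq u/(Rd)$, the inequality \eqref{choiceR} gives
\[
t + (nd+2)Q \leq \frac{d}{d+1}\,u + \frac{n+2}{R}\,u \leq \Bigl(1-\frac{R_0}{R}\Bigr)u = QH.
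\]
By \eqref{trunc}, the polynomial $P(X+r_j)$ has degree at most $t+(nd+1)Q$ in $z$ when $t$ is large. Hence, for each $f \in k[z]$ of degree $<Q$, there is a unique $\widehat{P} \in k[z,Z,X]$ with
\[
f \cdot P(X+r_j) = \widehat{P}\,|_{Z=z^Q}, \qquad \deg_z \widehat{P} < Q, \qquad \deg_Z \widehat{P} < H.
\]
The requirement $\deg_z \widehat{P} < Q - n\kappa$ amounts to at most $(n+1)Hn\kappa$ linear conditions on $f$. For large $Q$, it is therefore met by some $f \neq 0$.

For this $f$, all coefficients of $\widehat{P}(\Xi_\bc) \in k[z][\![Z]\!]$ have degree $<Q$ in $z$. Consequently, no cancellation occurs when we substitute $Z = z^Q$. Since $\xi = r_j + \Xi_\bc(z^Q)$, this substitution yields $f \cdot P(\xi)$. By \eqref{choiced}, the order of $f \cdot P(\xi)$ is at least
\[
(w+1)t \geq (w+1-\delta)u = Q \cdot (w+1-\delta)Rh.
\]
It follows that $\ord_Z \widehat{P}(\Xi_\bc) \geq \lfloor (w+1-\delta)Rh \rfloor$. Proposition \ref{generic} gives $\widehat{P}(\rho_\bc) = 0$. Substituting $Z = z^Q$, we obtain $P(r_{j+1}) = 0$, which proves the claim.

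Now, let $P \in k[z,X]$ satisfy $\deg_X P \leq n$ and $P(\xi) \neq 0$. We shall show that
\begin{equation} \label{final}
\ord P(\xi) \leq (w+1)\deg_z P + O(1),
\end{equation}
with a constant independent of $P$. Suppose first that $P$ is irreducible. There are only finitely many $P$ of bounded degree in $z$. By the claim, it therefore suffices to consider constant multiples of the $X - r_j$, for which \eqref{final} follows from \eqref{trunc}. A general $P$ is the product of a polynomial in $z$ and at most $n$ irreducible polynomials. Since $\ord$ and $\deg_z$ are additive, \eqref{final} holds in general.

If $P \in k[T][X]$ has degree $\leq n$ and height $q^t$, then $z^tP \in k[z,X]$ has degree $\leq t$ in $z$. Thus \eqref{final} gives $w_n(\xi) \leq w$. The general inequalities
\[
w_1 = w_1^* \leq w_i^* \leq w_i \leq w_n \qquad (1 \leq i \leq n)
\]
(cf.~\cite[\S\S\,2--3]{Oot}) now imply the assertion.
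\end{proof}

\begin{thm}[cf. Theorem \ref{TA}] \label{spectrum}
The set of values of $w_n$ on the algebraic Laurent series over $k$ is $\{0, 1, \dots, n-1\} \cup \{w \in \mbQ \mid w \geq n\}$.
\end{thm}
\begin{proof}
By Corollary \ref{wnrational}, every value belongs to this set. By Theorem \ref{realize}, every rational number $>n$ is a value. The value $0$ is taken on $k(T)$. For $1 \leq i \leq n$, the polynomial $X^{i+1} - TX^i - 1$ is linear in $T$ with coprime coefficients, so it is irreducible over $k(T)$. Its Newton polygon shows that it has a root in $k(\!(T^{-1})\!)$ of absolute value $q$. By Corollary \ref{wnrational}, this root has $w_n = i$. Thus all the stated values occur.
\end{proof}

\end{document}
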